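\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CE}{\mathbf{E}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\U}{\mathscr{U}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{\textbf{Non-Degenerate Multilinear Singular Integrals with Almost Full Rank}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

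\begin{abstract}
We prove $L^p$ estimates for singular integrals $\int\prod_{j<n}f_j(x+L_jt)K(t)\,dt$ on $\R^d$ far above the rank $\frac n2$ at which time-frequency analysis stops. Suppose that the singular subspace is non-degenerate of dimension $m$, that $\frac md\le(1-\epsilon)n$, and that $n\ge n_0(\epsilon)$. Then the operator is bounded for all H\"older exponents with $1<p_j\le\infty$ and $\epsilon<q<\infty$. The maps $L_j$ may have arbitrary real coefficients, and the operator may have polynomial modulation symmetries of high degree. The proof replaces wave packets by nilsequences. It rests on the fact that non-degeneracy lets the Gowers norms of many inputs multiply.
\end{abstract}

\section{Introduction}

Let $k\ge1$, let $L_1,\dots,L_{n-1}:\R^k\to\R^d$ be linear maps with trivial common kernel, and put $L_n:=0$.

\begin{definition}
Let $K$ be a tempered distribution on $\R^k$ whose Fourier transform is a function with
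\begin{equation}\label{Mikhlin}
|\partial^\alpha\widehat K(\tau)|\le|\tau|^{-|\alpha|},\qquad|\alpha|\le10dn.
\end{equation}
For $f_1,\dots,f_{n-1}\in\mathcal S(\R^d)$ and bounded, compactly supported $f_n$, define
\[
T(f_1,\dots,f_{n-1})(x):=\int_{\R^k}\prod_{j=1}^{n-1}f_j(x+L_jt)\,K(t)\,dt,\qquad
\Lambda(f_1,\dots,f_n):=\int T(f_1,\dots,f_{n-1})f_n.
\]
\end{definition}

The multiplier of $\Lambda$ is $\widehat K(-\sum_jL_j^*\xi_j)$. It is singular along
\[
\Gamma:=\Big\{\xi\in(\R^d)^n:\ \sum_j\xi_j=0,\ \sum_jL_j^*\xi_j=0\Big\},
\]
which has dimension $m=d(n-1)-k$. The number $\frac md$ is the \emph{rank}. We need only the first of the two non-degenerate conditions of Zhang \cite{Zhang}, called Type I there.

\begin{definition}
The subspace $\Gamma$ is non-degenerate if $\xi\mapsto(\xi_j)_{j\in A}$ is injective on $\Gamma$ for every $A\subset[n]$ with $\#A=\lceil\frac md\rceil$.
\end{definition}

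Lacey and Thiele \cite{LT1,LT2} bounded the bilinear Hilbert transform, for which $n=3$ and the rank is $1$. Muscalu, Tao and Thiele \cite{MTT} treated every rank below $\frac n2$ when $d=1$. Fractional ranks below $\frac n2$ were treated by Demeter, Pramanik and Thiele \cite{DPT} and by Zhang \cite{Zhang}. These works stop at $\frac n2$ for a structural reason. From that rank on, $\Lambda$ can be invariant under quadratic and higher modulations, and a decomposition into wave packets does not respect such symmetries.

For higher ranks one has cancellation estimates for truncated operators, due to Tao \cite{Tao}, Zorin-Kranich \cite{ZK}, and Durcik, Kova\v c and Thiele \cite{DKT}. Their constants grow with the number of scales. Two operators of rank exactly $\frac n2$ were recently bounded by OpenAI: the triangular Hilbert transform \cite{OAI1} and the trilinear Hilbert transform with slopes $1,2,3$ \cite{OAI2}. Hu \cite{Hu} extended the range of exponents for the latter. For $d=1$ we know of no published bound for a non-degenerate $\Gamma$ of rank above $\frac n2$.

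Our main theorem moves the threshold from $\frac n2$ to $(1-o(1))n$.

\begin{theorem}\label{Main}
For every $0<\epsilon<1$ there is $n_0=n_0(\epsilon)$ with the following property. Let $n\ge n_0$ and $d\ge1$. Suppose that $\Gamma$ is non-degenerate and $\frac md\le(1-\epsilon)n$. Then
\begin{equation}\label{MainLp}
\|T(f_1,\dots,f_{n-1})\|_q\lesssim\prod_{j=1}^{n-1}\|f_j\|_{p_j}
\end{equation}
whenever $1<p_j\le\infty$, $\epsilon<q<\infty$ and $\frac1q=\sum_{j<n}\frac1{p_j}$. Moreover, if $1<\gamma_j<\infty$ and $\sum_{j\le n}\frac1{\gamma_j}\le\frac1\epsilon$, then
\begin{equation}\label{MainSparse}
|\Lambda(f_1,\dots,f_n)|\lesssim\int_{\R^d}\sup_{J\ni x}\prod_{j=1}^n\big\langle|f_j|^{\gamma_j}\big\rangle_J^{1/\gamma_j}\,dx,
\end{equation}
where $J$ runs over cubes.
\end{theorem}

\begin{remark}
No rationality or genericity of $\Gamma$ is assumed, and no modulation symmetry is excluded. The theorem does not reach the multilinear Hilbert transforms, which have rank $n-2$, and it says nothing about small $n$. It concerns operators with a kernel, whereas \cite{MTT,DPT,Zhang} also allow multipliers that vary along $\Gamma$.
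\end{remark}

\begin{example}\label{Vandermonde}
Let $d=1$, let $k\le n-1$, and let $a_1,\dots,a_n$ be distinct real numbers with $a_n=0$. Consider
\[
T(f_1,\dots,f_{n-1})(x)=\int_{\R^k}\prod_{j=1}^{n-1}f_j(x+a_jt_1+a_j^2t_2+\dots+a_j^kt_k)\,K(t)\,dt.
\]
By Vandermonde's determinant, $\Gamma$ is non-degenerate of rank $n-k-1$. The theorem of \cite{MTT} requires $k+1>\frac n2$. Theorem \ref{Main} requires $k+1\ge\epsilon n$ and $n\ge n_0$. If $lk+1<n$, there is a non-zero $c\in\R^n$ with $\sum_jc_ja_j^i=0$ for $0\le i\le lk$, and $\Lambda$ is unchanged when each $f_j$ is multiplied by $e^{ic_jx^l}$. So Theorem \ref{Main} covers operators with modulation symmetries of any prescribed degree. The case $k=1$ is the multilinear Hilbert transform.
\end{example}

\begin{example}
Every proper subspace of $\{\sum_j\xi_j=0\}$ is the subspace $\Gamma$ of some operator $T$, and non-degeneracy fails only on a proper algebraic set of subspaces. Thus Theorem \ref{Main} applies at every fractional rank $\frac md\le(1-\epsilon)n$. For large $n$ it also shows that $T$ is bounded at ranks below $\frac n2$ without the Type II condition of \cite{Zhang}.
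\end{example}

Here is the idea of the proof. Split each input into a nilsequence and a remainder whose local Gowers norm $U^s$ is at most $\delta$, where $s$ depends only on $\epsilon$. Nilsequences were used in this way in \cite{Tao}. If several inputs are remainders, non-degeneracy gives a gain of $\delta$ from \emph{each} of them at a single scale. We show that if a bounded number of inputs are arbitrary and all others are nilsequences, then summing over all scales loses only $\delta^{-C}$, with $C$ depending only on $s$. When $n$ is large, there is room for enough remainders to beat this loss. The deep inputs are the inverse theorem of Leng, Sah and Sawhney \cite{LSS} and the equidistribution theorem of Leng \cite{Leng}.

\paragraph{Outline of the Paper.}
\begin{itemize}
\item Section \ref{SecND} derives the single-scale gain from non-degeneracy.
\item Section \ref{SecDis} reduces Theorem \ref{Main} to an estimate on a tree of dyadic cubes.
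\item Section \ref{SecNil} shows that the local distribution of a nilsequence changes at few scales.
\item Section \ref{SecSel} selects the nilsequences that approximate the inputs.
\item Section \ref{SecTree} estimates a tree on which most inputs are nilsequences.
\item Section \ref{SecProof} completes the proof, and Section \ref{SecRem} contains remarks.
\end{itemize}

\paragraph{Notations and Conventions.}
\begin{itemize}
\item We set $[n]:=\{1,\dots,n\}$, $Z:=\R^d\times\R^k$ and $\pi_j(x,t):=x+L_jt$. Averages are written $\langle f\rangle_I$ or $\E_{y\in I}f(y)$. A cube $I$ has center $c_I$ and side length $\ell(I)$. Boxes are parallel to the axes.
\item A \emph{tree} $\T$ is a finite set of dyadic cubes, all contained in one member $J_\T$ called the top, that contains every dyadic cube between a member and the top. The \emph{cost} of a partition of $\T$ into trees $\U$ is $\sum_\U|J_\U|/|J_\T|$. The cost of the common refinement of two partitions is at most the sum of their costs.
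\item The Gowers norm on $\R^d$ is given by $\|f\|_{U^s}^{2^s}:=\iint\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}f(x+\omega\cdot h)\,dh\,dx$, where $\mathcal C$ is complex conjugation. We write $\|f\|_{U^s(I)}$ for the norm of $f1_I$ after rescaling $I$ to $\Omega:=[0,1]^d$. We use the Gowers--Cauchy--Schwarz inequality and, for $s\ge2$, the invariance of $U^s$ under linear modulations \cite{Gowers}.
\item We fix $s:=\lceil4/\epsilon\rceil$ and $R:=\lfloor1/\epsilon\rfloor+1$. An integer $M\ge3$ depending only on $s$ is chosen in Section \ref{SecProof}. We put $n_*:=n-\lceil\frac md\rceil$ and take $n_0$ so large that
\begin{equation}\label{Room}
n_*\ge\max\big\{\tfrac12\epsilon n,\ 2(R+M)\big\}.
\end{equation}
\item Implicit constants may depend on $n,d$, the maps $L_j$ and the Lebesgue exponents. The letter $C$ denotes an exponent that depends \emph{only on $s$}, and $\poly(D)$ denotes a quantity that is $\lesssim D^C$. The proof depends on this distinction.
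\end{itemize}

\section{About the Non-Degenerate Condition}\label{SecND}

Let $B\subset[n]$ with $\#B\le n_*$. Non-degeneracy says that no non-zero element of $\Gamma$ is supported in $B$. Since $\Gamma=\{\xi:\sum_j\pi_j^*\xi_j=0\}$, this means that
\begin{equation}\label{Independent}
(\pi_j)_{j\in B}:Z\to(\R^d)^B\quad\text{is surjective.}
\end{equation}
The next lemma is the generalized von Neumann inequality of \cite{Gowers,GTprimes}, applied to a tensor product of several inputs.

\begin{lemma}\label{vN}
Let $A,E\subset[n]$ be disjoint with $\#A+\#E\le R+M$. Let $\Theta$ be a function on $Z$ whose Fourier transform is a measure of total variation at most $1$. If $g_1,\dots,g_n$ are bounded and supported in a ball of radius $O(1)$ about the origin, then
\[
\Big|\int_Z\Theta\prod_{j=1}^ng_j\circ\pi_j\Big|\lesssim\prod_{j\in E}\|g_j\|_1\prod_{j\in A}\|g_j\|_{U^s}\prod_{j\notin A\cup E}\|g_j\|_\infty.
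\]
\end{lemma}

\begin{proof}
The $\pi_j$ have trivial common kernel, so every character of $Z$ can be absorbed into the $g_j$ by modulations. Hence we may take $\Theta=1$. We also normalize $\|g_j\|_\infty\le1$ for $j\notin A\cup E$.

By \eqref{Room}, the indices outside $A\cup E$ can be split into classes $\mathcal J_1,\dots,\mathcal J_s$ with $\#(A\cup E\cup\mathcal J_i)\le n_*$. By \eqref{Independent} there are linear maps $v_i:(\R^d)^A\to Z$ with
\[
\pi_j(v_iu)=u_j\quad(j\in A),\qquad\pi_j(v_iu)=0\quad(j\in E\cup\mathcal J_i).
\]
Replace $z$ by $z+\sum_iv_iu^i$ and average over $u^1,\dots,u^s\in\Omega^A$. Only $z$ in a bounded set contribute. The factors with $j\in E$ depend on no $u^i$, and those with $j\in\mathcal J_i$ do not depend on $u^i$. So $s$ applications of Cauchy--Schwarz bound the average by
\[
\prod_{j\in E}|g_j(\pi_jz)|\prod_{j\in A}b_j(\pi_jz),\qquad
b_j(y)^{2^s}:=\E_{u^{i,0},u^{i,1}\in\Omega}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}g_j\Big(y+\sum_iu^{i,\omega_i}\Big).
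\]
The bound factors over $j\in A$ because different $j$ use independent coordinates of the $u^i$.

The integral $\int b_j^{2^s}$ is the one defining $\|g_j\|_{U^s}^{2^s}$, with the extra weight $\prod_i(1_\Omega*1_{-\Omega})(h_i)$. This weight is an average of characters in $h$, and each character can be absorbed into the functions at the vertices. Thus $\|b_j\|_1\lesssim\|b_j\|_{2^s}\le\|g_j\|_{U^s}$. It remains to integrate in $z$, using \eqref{Independent} for $A\cup E$.
\end{proof}

\section{Discretization}\label{SecDis}

We use local forms with vanishing marginals. They and their construction are adapted from \cite{OAI2}, as presented in \cite{Hu}.

\begin{definition}
A function $\Psi$ on $Z$ is admissible if $\|\Psi\|_{C^{3dn}}\le1$, if every $\pi_j$ maps its support into $[-\frac12,\frac12]^d$, and if $\int\Psi\cdot g\circ\pi_j=0$ for every $j$ and every bounded $g$. Given an admissible $\Psi_I$ for each cube $I$ of a dyadic grid, put
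\[
\Lambda_I(f_1,\dots,f_n):=\int_Z\Psi_I(z)\prod_{j=1}^nf_j\big(c_I+\ell(I)\pi_jz\big)\,dz.
\]
\end{definition}

\begin{theorem}\label{Local}
Assume \eqref{Room} and that $\Gamma$ is non-degenerate. Let $\T$ be a tree, let $f_j:\R^d\to[-1,1]$, and let $E\subset[n]$ with $\#E=R$. Suppose that $0<\sigma_j\le1$ and $\langle|f_j|\rangle_I\le\sigma_j$ for $j\in E$ and $I\in\T$. Then, with $\sigma:=\prod_{j\in E}\sigma_j$,
\[
\sum_{I\in\T}|I|\,|\Lambda_I(f_1,\dots,f_n)|\lesssim\sigma\log^C(e/\sigma)\,|J_\T|.
\]
\end{theorem}

We deduce Theorem \ref{Main} from Theorem \ref{Local} in three steps.

\begin{description}
\item[Decomposition of the kernel]
By \eqref{Mikhlin} and a Littlewood--Paley decomposition, $K=\sum_l2^{-lk}(\Delta^nK_l)(2^{-l}\cdot)$ with $|\partial^\alpha K_l(t)|\lesssim_\alpha(1+|t|)^{-10dn}$. Cut $K_l$ smoothly into a piece on the unit ball and pieces on the shells $|t|\sim2^u$, and collect the terms with the same value of $l+u$. This gives
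\[
K=\sum_{l\in\Z}2^{-lk}(\Delta^n\varphi_l)(2^{-l}\cdot)\quad\text{in }\mathcal S',
\]
where the $\varphi_l$ are supported in the unit ball and bounded in $C^{3dn+2n}$.

Choose $\chi\in C_c^\infty(\R^d)$ with $\sum_{a\in\Z^d}\chi(x-a)=1$. With $e_i$ the standard basis of $\R^k$, define
\[
\Delta_j:=\sum_{i=1}^k\big(\partial_{t_i}-(L_je_i)\cdot\nabla_x\big)^2,\qquad\Psi_l:=\Delta_1\cdots\Delta_n\big[\chi(x)\varphi_l(t)\big].
\]
Since $\Delta_j$ differentiates along $\ker\pi_j$, all marginals of $\Psi_l$ vanish. Also $\sum_a\Psi_l(x-a,t)=\Delta^n\varphi_l(t)$. Hence
\[
\Lambda(f_1,\dots,f_n)=\sum_{l\in\Z}\sum_{a\in\Z^d}2^{ld}\int_Z\Psi_l(z)\prod_jf_j\big(2^l(a+\pi_jz)\big)\,dz.
\]
In each term the functions are evaluated in a cube of side $O(2^l)$. That cube lies in a cube $I$ of comparable size from one of $3^d$ shifted dyadic grids, and each $I$ arises $O(1)$ times. So it suffices to estimate finite sums $\sum_I|I||\Lambda_I|$ over one grid.

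\item[Stopping times]
Suppose first that $\langle|f_j|^{\gamma_j}\rangle_I\le1$ for all $j$ and all $I\in\T$. We may assume that the $f_j$ are real. Splitting into level sets, write $f_j=\sum_{u\ge0}2^uf_{j,u}$ with $|f_{j,u}|\le1$ and $\langle|f_{j,u}|\rangle_I\lesssim2^{-u\gamma_j}$ on $\T$. Choose $\theta<1$ and $\alpha_j$ with $\frac1{\gamma_j}<\alpha_j\le\theta$ and $\sum_j\alpha_j\le\theta R$. For given $u_1,\dots,u_n$, apply Theorem \ref{Local} with $E$ the set of the $R$ indices for which $u_j\gamma_j$ is largest. Summing, we get
\[
\sum_{I\in\T}|I||\Lambda_I|\lesssim|J_\T|\sum_{u_1,\dots,u_n}\prod_j2^{u_j(1-\alpha_j\gamma_j)}\lesssim|J_\T|.
\]

For general functions we use the usual sparse stopping argument, as in \cite{CDO}. Start from a maximal cube $J$ of the finite sum. Stop at the maximal $I\subset J$ such that $\langle|f_j|^{\gamma_j}\rangle_I>2n\langle|f_j|^{\gamma_j}\rangle_J$ for some $j$. These cubes cover at most half of $J$. The cubes above them contribute $\lesssim|J|\prod_j\langle|f_j|^{\gamma_j}\rangle_J^{1/\gamma_j}$, which is controlled by the integral in \eqref{MainSparse} over the uncovered part of $J$. Iterating in the stopping cubes proves \eqref{MainSparse}.

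\item[Lebesgue bounds]
For $j<n$, choose $\gamma_j<p_j$ with $\frac1{\gamma_j}$ close to $\frac1{p_j}$. Let $w(x):=\prod_{j<n}\sup_{J\ni x}\langle|f_j|^{\gamma_j}\rangle_J^{1/\gamma_j}$, so that $\|w\|_q\lesssim\prod_j\|f_j\|_{p_j}$. If $q>1$, take $\gamma_n$ slightly below $q'$. Then \eqref{MainLp} follows from \eqref{MainSparse} and H\"older's inequality.

If $q\le1$, take $\gamma_n$ large and $|f_n|\le w^{q-1}$. The integrand in \eqref{MainSparse} is then at most $w^q$. Hence $\int|T|w^{q-1}\lesssim\int w^q$, and
\[
\int|T|^q\le\Big(\int|T|w^{q-1}\Big)^q\Big(\int w^q\Big)^{1-q}\lesssim\int w^q.
\]
\end{description}

\section{Nilsequences on Shrinking Cubes}\label{SecNil}

A nilmanifold is a quotient $G/G_\Z$ of a connected, simply connected nilpotent Lie group by a lattice. It carries a Mal'cev basis and the metric induced by the associated right-invariant metric on $G$, as in \cite{GTnil,Leng}. Lipschitz norms include the supremum norm. We write $G=G_{(1)}\supset G_{(2)}\supset\cdots$ for the lower central series. A \emph{horizontal character} is a continuous homomorphism $\eta:G\to\R$ with $\eta(G_\Z)\subset\Z$. Its height is that of its integer coordinate vector.

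\begin{definition}
Let $D\ge2$. A nilmanifold has size $D$ if its dimension is at most $D$ and its structure constants have height at most $e^D$. An orbit of size $D$ on $\R^r$ is a map $z\mapsto g(z)G_\Z$ into such a nilmanifold for which $\log g$ is a polynomial. A nilsequence of size $D$ is a function $F(g(z)G_\Z)$ with $\|F\|_{\Lip}\le e^D$.
\end{definition}

We abbreviate $F(g(z)G_\Z)$ to $F(g(z))$. In every orbit that we use, the step of $G$ and the degree of $\log g$ are bounded in terms of $s$. The coefficients of $\log g$ are unrestricted, so affine changes of variable preserve size. The number $r$ will affect implicit constants only.

We use the following standard facts about nilmanifolds of size $D$. See \cite[Appendix A]{GTnil}, and the appendices of \cite{Leng,LSS} for the dependence on the dimension.
\begin{enumerate}
\item[(N1)] The following operations give nilmanifolds of size $\poly(D)$: taking a product of at most $D$ nilmanifolds; changing to a Mal'cev basis adapted to the lower central series; passing to a connected subgroup whose Lie algebra is spanned by rational vectors of height at most $e^D$; and dividing by such a subgroup when it is normal. Lifting, restricting or descending a function along these operations multiplies its Lipschitz norm by at most $e^{\poly(D)}$. The same holds for composition with a lattice-preserving homomorphism or a left translation whose coefficients are at most $e^D$.
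\item[(N2)] Mal'cev coordinates map the unit cube onto $G/G_\Z$ with Lipschitz constant $e^{\poly(D)}$. Hence there is a partition of unity with at most $e^{\poly(D)}$ members, each of Lipschitz norm at most $e^{\poly(D)}$ and with support of diameter at most $e^{-D}$.
\item[(N3)] Let $G$ have step $\varsigma$ and let $\|F\|_{\Lip}\le e^D$. Then $F$ is uniformly within $e^{-D}$ of a sum of at most $e^{\poly(D)}$ functions $F_\xi$ with \emph{vertical frequency} $\xi$, meaning that $F_\xi(ux)=e^{2\pi i\xi(u)}F_\xi(x)$ for $u\in G_{(\varsigma)}$. The heights of the $\xi$ and the Lipschitz norms of the $F_\xi$ are at most $e^{\poly(D)}$.
\end{enumerate}

Our first lemma says that exponentially many translates of an orbit can be read from one orbit of polynomial size.

\begin{lemma}\label{Shifts}
Let $g$ be an orbit of size $D$ on $\R^r$, and let $h_1,\dots,h_l\in\R^r$ with $l\le D$. There is an orbit $\tilde g$ of size $\poly(D)$ such that, for each $\omega\in\Z^l$ with $|\omega|\le e^D$, the point $g(z+\omega\cdot h)G_\Z$ is an $e^{\poly(D)}$-Lipschitz function of $\tilde g(z)\tilde G_\Z$.
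\end{lemma}

\begin{proof}
Let $\kappa\ge1$ bound the degree of $\log g$, and filter $G$ by $G_0:=G$ and $G_i:=G_{(\lceil i/\kappa\rceil)}$. Take an adapted Mal'cev basis $(X_a)$. Let $\tilde G$ be the group of polynomial sequences $\Z^l\to G$ for this filtration, under pointwise multiplication. Let $\tilde G_\Z$ consist of those with values in $G_\Z$.

By \cite[Lemma 6.7]{GTnil}, the maps $\omega\mapsto\binom\omega\alpha X_a$ with $X_a\in\log G_{|\alpha|}$ form a Mal'cev basis of $\tilde G/\tilde G_\Z$. There are $\poly(D)$ of them, and their structure constants are bounded integer multiples of those of $G$. The step is unchanged. Let $\tilde g(z)$ be the sequence $\omega\mapsto g(z+\omega\cdot h)$. Evaluation at $\omega$ is a lattice-preserving homomorphism $\tilde G\to G$ with coefficients $\binom\omega\alpha$, so (N1) applies.
\end{proof}

The following is the one-parameter case of the main theorem of \cite{Leng}.

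\begin{theorem}[Leng]\label{LengThm}
Let $F(g(\cdot))$ be a nilsequence of size $D$ on $\R$, where $G$ has step $\varsigma$. Suppose that $F$ has a vertical frequency $\xi\ne0$ of height at most $e^D$, and that $|\E_{a\in[P]}F(g(a))|\ge e^{-D}$. Then either $P\le e^{\poly(D)}$, or there are at most $D$ horizontal characters $\eta$ of height at most $e^{\poly(D)}$ such that:
\begin{enumerate}
\item $\xi$ vanishes on $H_{(\varsigma)}$, where $H$ is their common kernel;
\item if $\eta(g(a))=\sum_i\alpha_i\binom ai$, then $\operatorname{dist}(\alpha_i,\Z)\le e^{\poly(D)}P^{-i}$ for $i\ge1$.
\end{enumerate}
\end{theorem}

We need a real version whose exponents do not depend on the number of variables.

\begin{lemma}\label{RealLeng}
Let $F(g(\cdot))$ be a nilsequence of size $D$ on $\R^r$, with $\varsigma$ and $\xi$ as in Theorem \ref{LengThm}. Suppose that $|\int_{\mathcal B}F(g(z))\,dz|\ge e^{-D}$ for some box $\mathcal B\subset[-1,1]^r$. Then there are horizontal characters $\eta$ of height at most $e^{\poly(D)}$ that satisfy the first conclusion of Theorem \ref{LengThm} and
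\[
|\eta(g(z))-\eta(g(0))|\le e^{\poly(D)},\qquad z\in[-1,1]^r.
\]
\end{lemma}

\begin{proof}
Use polar coordinates and integrate by parts along rays. For a set of unit vectors $\theta$ of measure $\gtrsim e^{-2D}$, there is $b\le\sqrt r$ with $|\int_0^bF(g(t\theta))\,dt|\gtrsim e^{-D}$. Necessarily $b\gtrsim e^{-2D}$.

Apply Theorem \ref{LengThm} to $a\mapsto g(ab\theta/P)$, and let $P\to\infty$ along a sequence on which the characters are the same. The coefficients $\alpha_i$ with $i\ge1$ tend to zero, so eventually $\operatorname{dist}(\alpha_i,\Z)=|\alpha_i|$. In the limit, $|\eta(g(t\theta))-\eta(g(0))|\le e^{\poly(D)}$ for $0\le t\le b$.

There are at most $e^{\poly(D)}$ possible tuples of characters. So for one tuple the required inequality holds on a subset of $[-1,1]^r$ of measure at least $e^{-\poly(D)}$. Since $\eta\circ g$ is a polynomial of bounded degree, the Remez inequality extends it to the whole cube.
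\end{proof}

For a polynomial phase, the next proposition is the familiar fact behind the estimate of Stein and Wainger \cite{SW}. At all but a few scales, the phase is either almost constant or oscillates rapidly.

\begin{proposition}\label{Flat}
Let $g$ be an orbit of size $D$ on $\R^r$ and let $z_0\in\R^r$. For all but $\poly(D)$ numbers $\ell\in2^\Z$, the following holds. For every $F$ with $\|F\|_{\Lip}\le e^D$ there is a constant $c$ such that
\[
\Big|\int_{\mathcal B}\big(F(g(z_0+\ell z))-c\big)\,dz\Big|\le e^{-D}\qquad\text{for all boxes }\mathcal B\subset[-1,1]^r.
\]
\end{proposition}

\begin{proof}
We induct on the step $\varsigma$, for all degrees at once. The case of the trivial group is clear. It suffices to count the exceptional $\ell$ below an arbitrary fixed bound. We may assume $z_0=0$. Multiplying $g$ on the right by a lattice element and on the left by a bounded element, and translating $F$ accordingly, we may also assume that $g(0)$ is the identity.

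Let $D_1=\poly(D)$ be large. Let $V_\ell$ be the real span of the horizontal characters $\eta$ of height at most $e^{D_1}$ with $|\eta\circ g|\le e^{D_1}$ on $[-\ell,\ell]^r$. These spaces grow as $\ell$ decreases. So the scales split into at most $D+1$ intervals on which $V_\ell$ is constant. Fix one such interval, with largest scale $\ell_1$. Let $H$ be the common kernel of $V_{\ell_1}$, and let $N:=H_{(\varsigma)}$. Both groups are rational of height $e^{\poly(D)}$, and $N$ is central. Let $F^N$ be the average of $F$ under the action of $N/(N\cap G_\Z)$.

Expand $F$ by (N3), with a sufficiently small error. Passing from $F$ to $F^N$ deletes exactly the terms for which $\xi$ does not vanish on $N$. Suppose that such a term had integral larger than $e^{-\poly(D)}$ over a box, at a scale $\ell$ of our interval. If $D_1$ is large enough, the characters given by Lemma \ref{RealLeng} lie in $V_\ell$. Their common kernel then contains $H$, so $\xi$ vanishes on $N$, a contradiction. Thus replacing $F$ by $F^N$ changes each integral by at most $\frac13e^{-D}$.

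Choose a basis $(\eta_a)$ of $V_{\ell_1}$ among its defining characters. Choose vectors $Y_a\in\log G$ of norm at most $e^{\poly(D)}$ that are dual to this basis, and put
\[
g_0(z):=\exp\Big(\sum_a\eta_a(g(z))Y_a\Big),\qquad g_1:=g_0^{-1}g.
\]
Then $g_1$ takes values in $H$, and $\log g_1$ is a polynomial of bounded degree. On $[-\ell,\ell]^r$ we have $|\eta_a\circ g|\lesssim e^{D_1}\ell/\ell_1$. So, after discarding the $\poly(D)$ largest scales of the interval, replacing $F^N(g)$ by $F^N(g_1)$ changes each integral by at most $\frac13e^{-D}$.

The function $F^N$ descends to the nilmanifold of $H/N$, which has step less than $\varsigma$ and size $\poly(D)$. The image of $g_1$ there does not depend on $F$. The induction hypothesis finishes the proof.
\end{proof}

We use Proposition \ref{Flat} on boxes near a diagonal. Fix $r_1,r_2\ge0$. For a dyadic cube $I\subset\R^d$, let
\begin{equation}\label{Boxes}
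\mathcal Q_I:=I^{r_1}\times\big[-\tfrac12\ell(I),\tfrac12\ell(I)\big]^{r_2}.
\end{equation}
Split the coordinates into two groups $y$ and $w$, so that $\mathcal Q_I=\mathcal Y_I\times\mathcal W_I$. The second group may be empty. Call $\psi$ a \emph{test function} if it has mean zero on $\mathcal Y_I$ and $\psi=\int1_{\mathcal B}\,d\mu(\mathcal B)$ for a complex measure $\mu$ on boxes $\mathcal B\subset\mathcal Y_I$ with $\|\mu\|\le e^D$. By the fundamental theorem of calculus, a smooth function has such a representation, with $\|\mu\|$ controlled by its rescaled $C^{\dim\mathcal Y_I}$ norm.

\begin{corollary}\label{Carleson}
Let $g(y,w)$ be an orbit of size $D$, and put
\[
a_I:=\sup_{F,\psi}\Big(\E_{w\in\mathcal W_I}\big|\E_{y\in\mathcal Y_I}\psi(y)F(g(y,w))\big|^2\Big)^{1/2},
\]
where $\|F\|_{\Lip}\le e^D$ and $\psi$ is a test function. Then, for every dyadic cube $J$ and $e^{-D}\le\tau\le1$,
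\[
\sum_{I\subset J}|I|\min\{\tau,a_I\}\le\tau\poly(D)|J|.
\]
\end{corollary}

\begin{proof}
Let $\lambda\ge D$ and $x\in J$. Apply Proposition \ref{Flat}, with size $\poly(\lambda)$, to the orbit $(g(y,w),g(y',w))$. As the center, take the point whose coordinates are copied from $(x,\dots,x,0)$. Suppose that $x\in I$ and that $\ell(I)$ is not exceptional. Expand the square in $a_I$ and write both copies of $\psi$ in terms of boxes. The constant $c$ contributes nothing because $\psi$ has mean zero. So $a_I\le e^{-\lambda}$.

Integrating in $x$, we see that the cubes $I\subset J$ with $a_I>e^{-\lambda}$ have total measure at most $\poly(\lambda)|J|$. Now sum over $\lambda=D,2D,4D,\dots$.
\end{proof}

\section{The Inverse Theorem and the Selection Algorithm}\label{SecSel}

We start from \cite[Theorem 1.2]{LSS}, which in our terms reads as follows.

\begin{theorem}[Leng--Sah--Sawhney]\label{LSSThm}
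Let $s\ge2$ and $0<\delta\le\frac12$. Let $f:\Z\to[-1,1]$ be supported in $[P]$, and suppose that $\sum_{x,h}\prod_{\omega\in\{0,1\}^s}f(x+\omega\cdot h)\ge\delta P^{s+1}$. Then there is a nilsequence $\phi$ of size $D=\poly(\log\frac1\delta)$ with $|\E_{a\in[P]}f(a)\phi(a)|\ge e^{-D}$.
\end{theorem}

Since the $L_j$ are real, we need nilsequences of a real variable. A weak consequence of Theorem \ref{LSSThm} suffices.

\begin{lemma}\label{WeakInverse}
Let $s\ge2$, and let $f:\R^d\to[-1,1]$ be supported in $\Omega$ with $\|f\|_{U^s}\ge\delta$. Then there is a nilsequence $\phi:\R^d\to[-1,1]$ of size $\poly(1/\delta)$ with $\int f\phi\ge e^{-\poly(1/\delta)}$.
\end{lemma}

\begin{proof}
All bounds below are independent of $P$. So, by approximation in $L^1$, we may assume that $f(x)=f_P(\lfloor Px\rfloor)$ for some $f_P$ supported in $\{0,\dots,P-1\}^d$. Then $\|f\|_{U^s}^{2^s}$ is an average of normalized discrete Gowers inner products of translates of $f_P$. Hence the normalized discrete norm of $f_P$ is at least $\delta$. The map $a\mapsto1+\sum_ia_i(2P)^{i-1}$ is a Freiman $2$-isomorphism on $\{0,\dots,P-1\}^d$, so it preserves parallelepipeds in both directions. Theorem \ref{LSSThm} therefore gives a nilsequence $F(g(a))$ on $\Z^d$ that correlates with $f_P$.

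Let $\chi\ge0$ be a fixed non-zero Lipschitz function supported in the interior of $\Omega$. It suffices to show that $\chi(\{y\})F(g(\lfloor y\rfloor))$ is a nilsequence of $y\in\R^d$ of size $\poly(1/\delta)$. We can then put $y=Px$, take a real or imaginary part, and normalize.

Let $\tilde G$ be the group from the proof of Lemma \ref{Shifts}, with $l=d$. Its elements extend to polynomial maps on $\R^d$, and $\R^d$ acts on it by translations. Form $\hat G:=\tilde G\rtimes\R^d$ with
\[
(p,u)(p',u'):=\big(p\cdot p'(\cdot+u),\,u+u'\big).
\]
Differentiation lowers degrees, so $\hat G$ is nilpotent of bounded step. With the lattice $\tilde G_\Z\rtimes\Z^d$ it gives a nilmanifold of size $\poly(1/\delta)$. The function
\[
\hat F(p,u):=\chi(\{u\})F\big(p(-\{u\})\big)
\]
is right-invariant under this lattice, and its Lipschitz norm is at most $e^{\poly(1/\delta)}$. Along the orbit $y\mapsto(1,y)(g,0)=(g(\cdot+y),y)$ it equals $\chi(\{y\})F(g(\lfloor y\rfloor))$.
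\end{proof}

Our single-scale gain is a power of $\delta$, so we need polynomial correlation, and we can afford polynomial size. Related trade-offs appear in the local inverse theorem of Gowers \cite{Gowers} and in the inverse theorem of Manners \cite{Manners}. We obtain the form we need by a power iteration with random sampling of translates, in the spirit of Croot and Sisask \cite{CS}.

Let $\clip$ denote truncation to $[-1,1]$. We use the following energy decrement, as in \cite{TTV}. If $f$ and $\psi$ take values in $[-1,1]$ and $\phi$ is real, then on any probability space
\begin{equation}\label{Decrement}
\E(f-\phi)\psi\ge\eta>0\quad\Longrightarrow\quad\E|f-\clip(\phi+\eta\psi)|^2\le\E|f-\phi|^2-\eta^2.
\end{equation}

\begin{proposition}\label{Inverse}
Let $s\ge1$, and let $f:\R^d\to[-1,1]$ be supported in $\Omega$ with $\|f\|_{U^s}\ge\delta$. Then there is a nilsequence $\phi:\R^d\to[-1,1]$ of size $\poly(1/\delta)$ with $\int f\phi\ge1/\poly(1/\delta)$.
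\end{proposition}

\begin{proof}
For $s=1$ take $\phi=\pm1$. Assume the statement for $s$. Let $\|f\|_{U^{s+1}}\ge\delta$, and put $\theta:=\delta^{2^{s+1}}$. Lebesgue norms and inner products in this proof are taken on $\Omega$.

\emph{Step 1: dual functions.} Let $b:\R^d\to[-1,1]$ be supported in $\Omega$, and put
\[
\mathcal Db(x):=\int\prod_{\omega\in\{0,1\}^s\setminus\{0\}}b(x+\omega\cdot h)\,dh.
\]
Then $|\mathcal Db|\le1$. We claim that for $0<\eta<1$ there is a nilsequence $\phi$ with values in $[-1,1]$, of size $\poly(1/\eta)$, such that $\|\mathcal Db-\phi\|_2\le\eta$.

Start with $\phi=0$, and let $\varrho:=(\mathcal Db-\phi)1_\Omega$. If $\|\varrho\|_2>\eta$, then either $\langle\varrho,-\phi\rangle\ge\eta^2/2$ or $\|\varrho\|_{U^s}\ge\langle\varrho,\mathcal Db\rangle\ge\eta^2/2$. Apply \eqref{Decrement} with $\psi=-\phi$ in the first case. In the second case, apply it with the nilsequence given by the induction hypothesis for $\varrho/2$. The process ends after $\poly(1/\eta)$ steps. The result is an $e^{\poly(1/\eta)}$-Lipschitz function of the nilsequences used, so the claim follows from (N1).

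\emph{Step 2: an eigenfunction.} Let $\mathcal A$ be the operator on $L^2(\Omega)$ with kernel
\[
\mathcal A(x,x+h):=\mathcal D\big(f\cdot f(\cdot+h)\big)(x).
\]
This kernel is symmetric and bounded by $1$, and $\langle\mathcal Af,f\rangle\ge\theta$. More generally, $\langle u,\mathcal Av\rangle$ is the Gowers inner product of order $s+1$ with $u1_\Omega$ and $v1_\Omega$ at two adjacent vertices and $f$ at all others.

The function $\mathcal A(\cdot,\cdot+h)$ depends continuously on $h$ in $L^2$. So we can approximate it by Step 1, with a choice that is piecewise constant in $h$. After symmetrizing and cutting off, we obtain a symmetric kernel
\[
\tilde{\mathcal A}(x,x+h)=\chi(x)\chi(x+h)\zeta_h(x),\qquad\|\tilde{\mathcal A}-\mathcal A\|_{L^2(\Omega^2)}\le\theta/100.
\]
Here $0\le\chi\le1_\Omega$ has Lipschitz norm $\poly(1/\delta)$, and each $\zeta_h$ is a nilsequence of size $\poly(1/\delta)$ with values in $[-1,1]$.

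Let $\mu\ge0.99\,\theta$ be the largest eigenvalue of $\tilde{\mathcal A}$, and let $u$ be a real unit eigenfunction, extended by zero. Then $|u|\le1/\mu$ and $\|u\|_{U^{s+1}}^2\ge\langle\mathcal Au,u\rangle\ge\theta/2$. Lemma \ref{WeakInverse} gives a nilsequence $\phi_0$ with values in $[-1,1]$, of size $\poly(1/\delta)$, such that $\langle\phi_0,u\rangle\ge e^{-\poly(1/\delta)}$.

\emph{Step 3: power iteration.} Given $\phi_i$, put $\alpha_i:=|\langle\phi_i,u\rangle|/\|\phi_i\|_2$. Stop if $\|\tilde{\mathcal A}\phi_i\|_2>\frac\mu4\|\phi_i\|_2$. Otherwise take $P:=\lceil4^{d+2}\mu^{-2}\rceil$ independent uniform points $h_a\in[-1,1]^d$, and set
\[
\phi_{i+1}(x):=\frac{2^d}P\sum_{a=1}^P\tilde{\mathcal A}(x,x+h_a)\,\phi_i(x+h_a).
\]
The expectation of $\phi_{i+1}$ is $\tilde{\mathcal A}\phi_i$. Hence
\[
\E\langle\phi_{i+1},u\rangle^2\ge\mu^2\langle\phi_i,u\rangle^2,\qquad
\E\|\phi_{i+1}\|_2^2\le\|\tilde{\mathcal A}\phi_i\|_2^2+\frac{4^d}P\|\phi_i\|_2^2\le\frac{\mu^2}8\|\phi_i\|_2^2.
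\]
We can therefore fix the points so that
\[
\langle\phi_{i+1},u\rangle^2-4\alpha_i^2\|\phi_{i+1}\|_2^2\ge\tfrac12\mu^2\langle\phi_i,u\rangle^2.
\]
This gives $\alpha_{i+1}\ge2\alpha_i$ and $|\langle\phi_{i+1},u\rangle|\ge\frac\mu2|\langle\phi_i,u\rangle|$. Since $\alpha_i\le1$, the process stops at some $i\le\poly(1/\delta)$, and then $\|\phi_i\|_2\ge e^{-\poly(1/\delta)}$.

Let $\phi:=\phi_i/\|\phi_i\|_2$. It is a linear combination, with total coefficient at most $e^{\poly(1/\delta)}$, of products of $3i+1$ translates of $\phi_0$, $\chi$ and the sampled $\zeta_h$. Each translation is a sum of some of the $iP$ sampled points. For $x\in\Omega$, we may replace $\chi$ by its periodization with period $i+3$. By (N1) and one application of Lemma \ref{Shifts}, $\phi$ agrees on $\Omega$ with a nilsequence of size $\poly(1/\delta)$. The stopping rule gives $\|\mathcal A\phi\|_2\ge\theta/5$.

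\emph{Step 4: return to $f$.} Put $\psi:=\mathcal A\phi$, $\eta:=\theta^2/50$ and $v:=\clip(\eta\phi)$. Then $|\psi|\le1$, $|\mathcal A\psi|\le1$ and $\|\eta\phi-v\|_1\le\eta^2$. Hence
\[
\langle v,\mathcal A\psi\rangle\ge\eta\|\mathcal A\phi\|_2^2-\eta^2\ge\eta^2.
\]
In this Gowers inner product, fix the increment $h$ in a direction along which the neighbor of $v$ is $f$. The Gowers--Cauchy--Schwarz inequality in the other $s$ directions shows that $\|1_\Omega\,v\,f(\cdot+h)\|_{U^s}\ge2^{-d}\eta^2$ for some $h\in[-1,1]^d$. By the induction hypothesis, there is a nilsequence $\phi'$ with values in $[-1,1]$, of size $\poly(1/\delta)$, such that $\int1_\Omega\,v\phi'f(\cdot+h)\ge1/\poly(1/\delta)$. Replace $1_\Omega$ by a Lipschitz approximation, extended with period $4$, and translate by $-h$. This gives the required nilsequence.
\end{proof}

We return to the value of $s$ fixed in the introduction.

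\begin{proposition}\label{Selection}
Let $\T$ be a tree, let $f:\R^d\to[-1,1]$, and let $0<\delta<1$. There is a partition of $\T$ into trees $\U$, of cost $\poly(1/\delta)$, and there are nilsequences $S_\U:\R^d\to[-1,1]$ of size $\poly(1/\delta)$, such that
\[
\|f-S_\U\|_{U^s(I)}\le\delta,\qquad I\in\U.
\]
\end{proposition}

\begin{proof}
By Proposition \ref{Inverse} there is $\eta=1/\poly(1/\delta)$ with the following property. If $|S|\le1$ and $\|f-S\|_{U^s(I)}>\delta$, then $\langle(f-S)\phi\rangle_I\ge\eta$ for some nilsequence $\phi$ of size $\poly(1/\delta)$ with values in $[-1,1]$. Start at $J:=J_\T$ with $S=0$ and a counter equal to zero, and run the following algorithm.
\begin{description}
\item[Step 1] While $\|f-S\|_{U^s(I)}>\delta$ at the current cube $I$, replace $S$ by $\clip(S+\eta\phi)$ and increase the counter by one. Assign the final $S$ to $I$.
\item[Step 2] If the counter is below $2\eta^{-2}$, pass $S$ and the counter to the children of $I$ in $\T$. Otherwise start a new run at each of these children.
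\end{description}
By \eqref{Decrement}, each update at $I$ lowers $\int_I|f-S|^2$ by at least $\eta^2|I|$. So there are at most $4\eta^{-2}$ updates at one cube. The counter thus never exceeds $6\eta^{-2}$, and every $S$ has size $\poly(1/\delta)$.

For the same reason, the sum of $|I|$ over all updates of the first run is at most $\eta^{-2}|J|$. Hence the cubes at which this run starts new runs cover at most half of $J$. Take as tops all cubes at which a run starts or an update occurs. Summing a geometric series, the cost is at most $2(1+\eta^{-2})$.
\end{proof}

\section{Colorings and the Tree Estimate}\label{SecTree}

This section proves the following estimate. Its exponent of $D$ does not depend on $M$.

\begin{proposition}\label{TreeEstimate}
Let $\T$ be a tree, and let $A,E\subset[n]$ be disjoint with $\#A=M$ and $\#E=R$. Let $g_j:\R^d\to[-1,1]$ and $0<\delta,\sigma_j\le1$. Suppose that:
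\begin{enumerate}
\item $\langle|g_j|\rangle_I\le\sigma_j$ for $j\in E$ and $I\in\T$;
\item $\|g_j\|_{U^s(I)}\le\delta$ for $j\in A$ and $I\in\T$;
\item $g_j$ is a nilsequence of size $D$ for $j\notin A\cup E$.
\end{enumerate}
Put $\sigma:=\prod_{j\in E}\sigma_j$ and assume $e^{-D}\le\delta^M\sigma$. Then
\[
\sum_{I\in\T}|I|\,|\Lambda_I(g_1,\dots,g_n)|\le\delta^{M-2}\sigma\poly(D)\,|J_\T|.
\]
\end{proposition}

The functions with $j\in A\cup E$ occupy independent variables, so the form is a paraproduct with an oscillating weight. We will show that the weight sees each of these functions only through certain conditional expectations. These behave like martingales across the scales.

\begin{definition}
A coloring of size $D$ is a family $\rho=(\rho_\beta)$ of at most $e^D$ non-negative nilsequences of size $D$ on $\R^d$, with a common orbit, such that $\sum_\beta\rho_\beta=1$.
\end{definition}

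Given a cube $I$, choose $y\in I$ uniformly at random, and then a color $\beta$ with probability $\rho_\beta(y)$. If several colorings are present, their colors are chosen independently given $y$. A pair of colorings is again a coloring, with the products as weights. In this section $\|\cdot\|_p$ refers to this probability space, and $\CE_I^\rho$ is conditional expectation with respect to the color of $\rho$. For $\nu\in\Z^d$ we put
\[
\psi_{I,\nu}(y):=e^{2\pi i\nu\cdot(y-c_I)/\ell(I)}.
\]

\begin{lemma}\label{Bessel}
Let $\rho$ be a coloring of size $D$, let $0<|\nu|\le e^D$, and let $e^{-D}\le\tau\le1$. Suppose that $f:\R^d\to[-1,1]$ and $\langle|f|\rangle_I\le\tau$ for all $I$ in a tree $\T$. Then
\[
\sum_{I\in\T}|I|\Big(\tau^{-2}\big\|\CE_I^\rho(\psi_{I,\nu}f)\big\|_1^2+\big\|\CE_I^\rho(\psi_{I,\nu}f)\big\|_2^2\Big)\le\poly(D)|J_\T|.
\]
\end{lemma}

\begin{proof}
We may assume $f\ge0$. Write $\psi:=\psi_{I,\nu}$ and $J:=J_\T$. Let $f_{I,p}$ be the conditional expectation of $f$ given the color and the dyadic subcube of side $2^{-p}\ell(I)$ that contains $y$. We have
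\[
\CE_I^\rho(\psi f)=f_{I,0}\,\CE_I^\rho\psi+\CE_I^\rho\big(\psi(f-f_{I,0})\big).
\]

Let $b_I:=\|\CE_I^\rho\psi\|_1=\sum_\beta|\langle\psi\rho_\beta\rangle_I|$. The first term has $L^1$ norm at most $\min\{\tau,b_I\}$, and its squared $L^2$ norm is at most $\min\{1,b_I\}$. Since $\psi$ has mean zero, Corollary \ref{Carleson} with size $\poly(D)$ gives the required bound for this term.

For the second term, write $\psi=\sum_{p\ge1}\psi_p$ as a sum of dyadic martingale differences. Then $|\psi_p|\lesssim\min\{1,2^{-p}|\nu|\}$. Hence, for $t=1,2$,
\begin{equation}\label{Layers}
\big\|\CE_I^\rho\big(\psi(f-f_{I,0})\big)\big\|_t\lesssim\sum_{p\ge1}\min\{1,2^{-p}|\nu|\}\,\|f_{I,p}-f_{I,0}\|_t.
\end{equation}
The functions $f_{I,0}$ form a martingale as $I$ shrinks. By orthogonality,
\[
\sum_{I\subset J}|I|\,\|f_{I,p}-f_{I,0}\|_2^2\le p|J|.
\]
For $t=1$, let $\Phi(x):=x\log x$. For $I\in\T$, Pinsker's inequality gives
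\[
\|f_{I,p}-f_{I,0}\|_1^2\le2\tau\big(\E\Phi(f_{I,p})-\E\Phi(f_{I,0})\big).
\]
The differences on the right are non-negative for all $I\subset J$, and they telescope. Also $\Phi\le0$ on $[0,1]$, and $\E\Phi(f_{J,0})\ge\Phi(\langle f\rangle_J)\ge-\tau\log(e/\tau)$. Therefore
\[
\sum_{I\in\T}|I|\,\|f_{I,p}-f_{I,0}\|_1^2\le2p\,\tau^2\log(e/\tau)|J|.
\]
Insert these two bounds into \eqref{Layers} and use Minkowski's inequality.
\end{proof}

Now let $\mathcal Q_I=I\times\mathcal W_I$ be as in \eqref{Boxes}, with $y$ the coordinate in one copy of $I$. Let $W(y,w)$ be a nilsequence of size $D$ with values in $[-1,1]$. For a random variable $\phi$ on the probability space above, define
\[
[\phi]_I:=\Big(\E_{w\in\mathcal W_I}\big|\E\big[\phi\,W(y,w)\big]\big|^2\Big)^{1/2}.
\]

\begin{lemma}\label{Colorings}
For every $\lambda\ge D$ and every tree $\T$, there is a partition of $\T$ into trees $\U$, of cost $\poly(\lambda)$, and there are colorings $\rho_\U$ of size $\poly(\lambda)$, such that
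\[
[\phi-\CE_I^{\rho_\U}\phi]_I\le e^{-\lambda}\|\phi\|_2,\qquad I\in\U.
\]
Here $\phi$ may depend on $y$ and on the colors of any number of colorings.
\end{lemma}

\begin{proof}
Put $\Sigma_I(y,y'):=\E_{w\in\mathcal W_I}W(y,w)W(y',w)$. For a coloring $\rho$, define
\[
\mathcal V(I):=\E_{y'\in I}\big\|\Sigma_I(\cdot,y')-\CE_I^\rho\Sigma_I(\cdot,y')\big\|_2^2.
\]
Let $\varrho:=\phi-\CE_I^\rho\phi$, and let $(y',\varrho')$ be an independent copy of $(y,\varrho)$. Then $[\varrho]_I^2=\E[\varrho\,\overline{\varrho'}\,\Sigma_I(y,y')]$. Since $\varrho$ is orthogonal to functions of the color, we may subtract $\CE_I^\rho\Sigma_I(\cdot,y')$ from the kernel. This gives $[\varrho]_I^2\le\mathcal V(I)^{1/2}\|\phi\|_2^2$. So it suffices to arrange $\mathcal V(I)\le\tau:=e^{-4\lambda}$.

\emph{A coloring for one cube.} Fix $I$, and identify $\mathcal W_I$ with a torus. Choose $w_0$ and $h$ in it independently and uniformly. The points $w_a:=w_0+ah$, $1\le a\le P:=\lceil16/\tau\rceil$, are uniform and pairwise independent. So for some choice of $w_0$ and $h$,
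\[
\E_{y,y'\in I}\big|\Sigma_I(y,y')-\E_{a\in[P]}W(y,w_a)W(y',w_a)\big|^2\le\tau/16.
\]
As vectors, the differences $w_a-w_0$ are integer combinations of $h$ and the periods of the torus, with coefficients $O(P)$. By Lemma \ref{Shifts}, all the functions $W(\cdot,w_a)$ are $e^{\poly(\lambda)}$-Lipschitz functions of one orbit of size $\poly(\lambda)$. A sufficiently fine partition of unity from (N2) now gives a coloring of size $\poly(\lambda)$ with $\mathcal V(I)\le\tau/4$.

\emph{Passing to children.} Let $I'$ run over the children of $I$, and note that $\mathcal W_{I'}\subset\mathcal W_I$. Let $b_I$ be the sum over $I'$ of
\[
\E_{y,y'\in I}\big|\Sigma_{I'}(y,y')-\Sigma_I(y,y')\big|
+\E_{w,w'\in\mathcal W_I}\big|(\E_{y'\in I'}-\E_{y'\in I})\,W(y',w)W(y',w')\big|.
\]
Corollary \ref{Carleson} applies to both terms, with size $\poly(\lambda)$. It gives
\begin{equation}\label{SmallErrors}
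\sum_{I\in\T}|I|\min\{\tau,b_I\}\le\tau\poly(\lambda)|J_\T|.
\end{equation}
We claim that, for every fixed coloring,
\begin{equation}\label{Super}
\E_{I'}\mathcal V(I')\le\mathcal V(I)+O(b_I).
\end{equation}
Conditional expectation is the best approximation by a function of the color. So in $\mathcal V(I')$ we may use $\CE_I^\rho\Sigma_I(\cdot,y')$ as the approximant, and then replace $\Sigma_{I'}$ by $\Sigma_I$ at a cost $O(b_I)$. With $\varrho_w:=W(\cdot,w)-\CE_I^\rho W(\cdot,w)$, this gives
\[
\mathcal V(I')\le\E_{w,w'\in\mathcal W_I}\Big(\E\big[\varrho_w\varrho_{w'}\,\big|\,y\in I'\big]\ \E_{y'\in I'}W(y',w)W(y',w')\Big)+O(b_I).
\]
Since $|\varrho_w|\le2$, we may replace $\E_{y'\in I'}$ by $\E_{y'\in I}$ at a further cost $O(b_I)$. The average of the resulting expression over $I'$ is $\mathcal V(I)$, which proves \eqref{Super}.

\emph{Stopping.} At the top of $\T$, choose a coloring with $\mathcal V\le\tau/4$. Keep it down to the maximal cubes with $\mathcal V>\tau$, and start again at these cubes. This defines the trees $\U$. By concavity, \eqref{Super} remains true when $\mathcal V$ and $b_I$ are replaced by their minima with $\tau$. Summing that inequality over $\U$, we find that the cubes where $\U$ stops have total measure at most
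\[
\tfrac14|J_\U|+O\Big(\tau^{-1}\sum_{I\in\U}|I|\min\{\tau,b_I\}\Big).
\]
Sum over $\U$ and use \eqref{SmallErrors}. The cost is at most $\poly(\lambda)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{TreeEstimate}]
Put $B:=A\cup E$, and set $\sigma_j:=1$ for $j\in A$. By \eqref{Independent} we can take linear coordinates $((y_j)_{j\in B},v)$ on $Z$, with $v\in\R^{r_2}$, such that $y_j=\pi_jz$ and $v$ vanishes on $\R^d\times\{0\}$. We scale $v$ so that it lies in $[-\frac12,\frac12]^{r_2}$ on the support of every admissible function. Define $\mathcal Q_I$ by \eqref{Boxes} with $r_1=\#B$. The weight
\[
W:=\prod_{j\notin B}g_j\circ\pi_j
\]
is a nilsequence on $Z$ of size $\poly(D)$, with values in $[-1,1]$.

Expand $\Psi_I$ in a Fourier series in the variables $y_j$. Then $\Lambda_I=\sum_{\nu\in(\Z^d)^B}(1+|\nu|)^{-2dn}\Lambda_I^\nu$, where
\[
\Lambda_I^\nu:=\E_{((y_j),v)\in\mathcal Q_I}\ \Psi_{I,\nu}\Big(\frac v{\ell(I)}\Big)\,W\,\prod_{j\in B}(\psi_{I,\nu_j}g_j)(y_j).
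\]
The functions $\Psi_{I,\nu}$ are supported in $[-\frac12,\frac12]^{r_2}$ and bounded in $C^{r_2+1}$. In particular their Fourier transforms are bounded in $L^1$. We fix $\nu$, and replace $D$ by $\poly(D)+\log(2+|\nu|)$, so that $W$ has size $D$ and $|\nu|\le e^D$. It suffices to prove the estimate for $\Lambda_I^\nu$, since the result can be summed in $\nu$.

\emph{Case 1: at most one $\nu_j$ is non-zero.} Since the marginals of $\Psi_I$ vanish, $\Psi_{I,\nu}$ has mean zero. Integrating first in $v$ gives $|\Lambda_I^\nu|\lesssim a_I$, with $a_I$ as in Corollary \ref{Carleson}. Lemma \ref{vN}, rescaled to $I$, gives $|\Lambda_I^\nu|\lesssim\delta^M\sigma$. Here and below, the functions with $j\notin B$ are first restricted to a bounded dilate of $I$, which does not change $\Lambda_I^\nu$. Now apply Corollary \ref{Carleson} with $\tau=\delta^M\sigma$.

\emph{Case 2: $\nu_a\ne0$ and $\nu_b\ne0$ for two distinct $a,b\in B$.} Put $\phi_a:=\psi_{I,\nu_a}g_a$ and $\phi_b:=\psi_{I,\nu_b}g_b$. Regard $\Lambda_I^\nu=\mathcal F_I(\phi_a,\phi_b)$ as a bilinear form in these two functions. We extend $\mathcal F_I$ to random variables by first averaging out their colors. At least $M-2$ indices of $A$ differ from $a$ and $b$. So Lemma \ref{vN}, with $E\cup\{a,b\}$ in place of $E$, gives
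\begin{equation}\label{Envelope}
|\mathcal F_I(\phi,\phi')|\lesssim\delta^{M-2}\frac\sigma{\sigma_a\sigma_b}\|\phi\|_1\|\phi'\|_1.
\end{equation}
Integrating first in $y_a$ or in $y_b$, and using Cauchy--Schwarz, we also have
\begin{equation}\label{Seminorms}
|\mathcal F_I(\phi,\phi')|\lesssim\min\big\{[\phi]_I\|\phi'\|_2,\ \|\phi\|_2[\phi']_I\big\}.
\end{equation}
Each seminorm is formed in the variable of its own function.

For $u\ge0$ and $j\in\{a,b\}$, apply Lemma \ref{Colorings} in the variable $y_j$, with $\lambda_u:=2^uD$. At the cube $I$, let $\CE_j^u$ be the resulting conditional expectation. Let $\phi_j^u$ be the conditional expectation of $\phi_j$ given the two colors with indices $u$ and $u+1$. Then $\CE_j^u\phi_j=\CE_j^u\phi_j^u$ and $\CE_j^{u+1}\phi_j=\CE_j^{u+1}\phi_j^u$. Lemma \ref{Colorings}, applied to $\phi_j^u$, therefore gives
\[
\big[\CE_j^{u+1}\phi_j-\CE_j^u\phi_j\big]_I\le2e^{-\lambda_u}\|\phi_j^u\|_2.
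\]
By the same lemma and \eqref{Seminorms}, $\mathcal F_I(\CE_a^u\phi_a,\CE_b^u\phi_b)\to\Lambda_I^\nu$ as $u\to\infty$. Telescope in $u$, using \eqref{Envelope} for the first term and \eqref{Seminorms} for the differences. We obtain
\[
|\Lambda_I^\nu|\lesssim\delta^{M-2}\sigma\,\frac{\|\CE_a^0\phi_a\|_1}{\sigma_a}\,\frac{\|\CE_b^0\phi_b\|_1}{\sigma_b}
+\sum_{u\ge0}e^{-\lambda_u}\|\phi_a^u\|_2\|\phi_b^u\|_2.
\]
The colorings with indices $u$ and $u+1$ are constant on the trees of a partition of cost $\poly(\lambda_u)$. Apply Cauchy--Schwarz in $I$, and then Lemma \ref{Bessel} on each of these trees. This gives
\[
\sum_{I\in\T}|I||\Lambda_I^\nu|\le\Big(\delta^{M-2}\sigma\poly(D)+\sum_{u\ge0}e^{-\lambda_u}\poly(\lambda_u)\Big)|J_\T|.
\]
The last sum is at most $e^{-D}\poly(D)\le\delta^M\sigma\poly(D)$.
\end{proof}

\section{Boundedness of the Singular Integrals}\label{SecProof}

We prove Theorem \ref{Local}. By Section \ref{SecDis}, this also proves Theorem \ref{Main}.

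For $j\notin E$ and $i\ge1$, apply Proposition \ref{Selection} to $f_j$ with $\delta=2^{-i}$. At a cube $I\in\T$, write $S_j^i$ for the resulting nilsequence, and put $S_j^0:=0$. Then
\[
\|f_j-S_j^i\|_{U^s(I)}\le2^{-i},\qquad i\ge0.
\]

Fix $I$ and a large integer $i_*$. For each $j\notin E$, write $f_j$ as the sum of the pieces $S_j^i-S_j^{i-1}$ with $1\le i\le i_*$, and the piece $f_j-S_j^{i_*}$, to which we give the level $i=\infty$. Expand $\Lambda_I$ by multilinearity. A term is described by its levels $(i_j)_{j\notin E}$. Order the pairs $(i_j,j)$ lexicographically. Let $A$ be the set of the indices of the $M$ largest pairs, and let $(i,j_0)$ be the next largest pair.

The terms with $i=\infty$ add up to $O(1)$ forms with bounded inputs, each containing some $f_j-S_j^{i_*}$. By Lemma \ref{vN} they tend to zero as $i_*\to\infty$. For finite $i$, we add all terms with the same $(i,j_0,A)$. Put $i(j):=i$ for $j<j_0$ and $i(j):=i-1$ for $j>j_0$. The sums over the other levels telescope, and we get
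\[
\Lambda_I(f_1,\dots,f_n)=\sum_{i\ge1}\sum_{j_0,A}\Lambda_I(g_1,\dots,g_n),\qquad
g_j:=\begin{cases}
f_j,&j\in E,\\
f_j-S_j^{i(j)},&j\in A,\\
S_j^i-S_j^{i-1},&j=j_0,\\
S_j^{i(j)},&\text{otherwise.}
\end{cases}
\]

Fix $i$, $j_0$ and $A$. The partitions for the levels $i-1$ and $i$, over all $j\notin E$, have a common refinement of cost $\poly(2^i)$. On each tree of this refinement, the $g_j$ do not depend on $I$. After division by $2$, they satisfy the hypotheses of Proposition \ref{TreeEstimate} with
\[
\delta=2^{-i},\qquad D=\poly(2^i)+\log(1/\sigma).
\]
The requirement $e^{-D}\le\delta^M\sigma$ affects only the implicit constant in $D$. Consequently there is an exponent $C_*$, depending only on $s$, such that
\[
\sum_{I\in\T}|I|\,|\Lambda_I(f_1,\dots,f_n)|\lesssim\sigma\log^{C_*}(e/\sigma)\,|J_\T|\sum_{i\ge1}2^{C_*i}\,2^{-(M-2)i}.
\]
We choose $M:=\lceil C_*\rceil+3$, so that the series converges, and then choose $n_0$ according to \eqref{Room}. Both numbers depend only on $\epsilon$. This completes the proof. \qed

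\section{Final Remarks}\label{SecRem}

\begin{enumerate}
\item The rank and the non-degenerate condition were used only through \eqref{Room} and \eqref{Independent}. So for large $n$ the conclusions of Theorem \ref{Main} hold whenever any $\lceil\epsilon n\rceil$ of the maps $\pi_j$ are jointly surjective. This includes many degenerate subspaces.

\item The size of a nilsequence is unchanged by linear substitutions. Thus the maps $L_j$ affect the constants only through the linear algebra in Sections \ref{SecND}, \ref{SecDis} and \ref{SecTree}. In particular the bounds are uniform on compact sets of non-degenerate data, and no Diophantine property of the coefficients plays a role.

\item We have not computed $n_0(\epsilon)$. It depends on the exponents in Theorems \ref{LengThm} and \ref{LSSThm}.

\item The argument needs $n_*$ to exceed a quantity that grows with the Gowers order $s\sim n/n_*$. For the multilinear Hilbert transform, which is Example \ref{Vandermonde} with $k=1$, one has $n_*=2$. There Lemma \ref{vN} has no room to multiply Gowers norms, and our method gives no bound.
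\end{enumerate}

\end{document}
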